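\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,bm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bh}{\bm{h}}
\DeclareMathOperator{\tr}{tr}

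\begin{document}

\title{A sublinear exponent for nearly orthogonal sets of vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s asked for the largest size of a set of non-zero vectors in $\R^d$ in which any $k$ vectors include an orthogonal pair. We prove the upper bound $d^{o(k)}$; earlier bounds have an exponent linear in $k$. We also prove that an $n$-vertex graph with no independent set of size $k$ has Lov\'asz number $O(n^{1-\omega(1)/k})$, where $\omega(1)\to\infty$ as $k\to\infty$, improving the bound $O(n^{1-2/k})$ of Alon and Kahale.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
How many non-zero vectors can $\R^d$ hold if any $k$ of them include an orthogonal pair? The question is due to Erd\H{o}s (see \cite{NeRo}). For $k=2$ the answer is $d$. For $k=3$ it is $2d$, by a theorem of Rosenfeld \cite{Rose}, of which Deaett \cite{Dea} found a short proof. F\"uredi and Stanley \cite{FuSt} showed that $k-1$ orthogonal bases are not optimal in general, and Alon and Szegedy \cite{AlSz} showed that the answer exceeds any given power of $d$ once $k$ is large enough. For large fixed $k$, the problem is therefore to find the exponent of $d$.

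Ramsey's theorem bounds this exponent by $k-1$, because no $d+1$ of the vectors are pairwise orthogonal. Brada\v{c} \cite{Bra} recently proved that $k-1$ is the true exponent of the off-diagonal Ramsey number $R(k,d+1)$, so any improvement has to use more of the geometry. The geometry has so far been shown to save a constant factor in the exponent \cite{BLS}.

The question has also been studied over finite fields, in two forms. When self-orthogonal vectors are allowed, the extremal sets are exponentially large. Mohammadi and Petridis \cite{MoPe} solved the case $k=3$ over fields of odd order $q\geq7$, and proved the bound $(k-1+o_{q\to\infty}(1))q^{d/2}$ for general $k$ and odd $q$. When self-orthogonal vectors are excluded, the Ramsey bound applies again. Haviv, Mattheus, Milojevi\'c and Wigderson \cite{HMMW}, extending work of Chawin and Haviv \cite{ChHa}, showed that in each fixed positive characteristic the exponent is then at least a constant times $k/\log k$. They raised the problem of narrowing the gaps between the bounds, both there and over $\R$.

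Erd\H{o}s was prompted by a question of Lov\'asz, in which the dimension is unrestricted and one asks how long the sum of $n$ such unit vectors can be (see \cite{BLS}). This leads to the problem of bounding the Lov\'asz number $\vartheta(G)$ of a graph with no independent set of size $k$.

In this paper we show that the exponent in Erd\H{o}s' problem is $o(k)$, and we prove the corresponding bound for $\vartheta$. Both follow from a new moment inequality for the inner product of two random vectors.

\subsection{Notation and definitions}
We write $[n]=\{1,\dots,n\}$, and logarithms are natural unless a base is shown. For vectors, tensors and operators alike, $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ denote the Euclidean inner product and norm. In particular, the norm of an operator is always its Hilbert--Schmidt norm. We write $X\preceq X'$ if $X'-X$ is positive semidefinite.

\begin{definition}
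A set $S\subset\R^d\setminus\{\bm0\}$ is \emph{$(k,2)$-orthogonal} if any $k$ of its elements include two that are orthogonal. We denote the maximum size of such a set by $\cS_{k,2}(d)$. Vectors $\bv_1,\dots,\bv_k$ are \emph{pairwise acute} if $\ip{\bv_i}{\bv_j}>0$ for all $i\neq j$. We denote by $\cA_k(d)$ the maximum size of a subset of $\R^d\setminus\{\bm0\}$ that does not contain $k$ pairwise acute vectors.
\end{definition}

Clearly $\cS_{k,2}(d)\leq\cA_k(d)$. Graphs have no loops or multiple edges, $e(G)$ is the number of edges of $G$, and $\alpha(G)$ is its independence number. For a graph $G$ on $[n]$ we use the following formula of Lov\'asz \cite[Theorem~5]{Lov}:
\begin{equation}\label{eqn:theta}
\vartheta(G)=\max\sum_{i=1}^n\ip{\bh}{\bv_i}^2 .
\end{equation}
The maximum is over all unit vectors $\bh,\bv_1,\dots,\bv_n$, in any dimension, such that $\ip{\bv_i}{\bv_j}=0$ whenever $ij$ is an edge.

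Given a random vector $\bu$, we write $\bu'$ for an independent copy of it. For a graph $H$ we take independent copies $\bu_x$, one for each vertex $x$, and set
\[
t(H,\bu)=\E\prod_{xy\in E(H)}\ip{\bu_x}{\bu_y}^2 .
\]

\begin{definition}
A random vector $\bu$ is \emph{$(L,\Gamma)$-spread} if $t(H,\bu)\leq\Gamma^{e(H)}$ for every bipartite graph $H$ with at most $L$ edges.
\end{definition}

This is a version of the grid norm conditions of Kelley, Lovett and Meka \cite{KLM}. Informally, it says that the mean of $\ip{\bu}{\bu'}^2$ cannot be raised much above $\Gamma$ by conditioning both vectors on an event that is not too rare.

\subsection{Previous results for nearly orthogonal sets}
For fixed large $k$, the bounds of Alon and Szegedy \cite{AlSz} and of Balla, Letzter and Sudakov \cite{BLS} are
\begin{equation}\label{eqn:oldS}
d^{\,\Omega(\log k/\log\log k)}\leq\cS_{k,2}(d)\leq O_k(d^{k/3}).
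\end{equation}
Balla \cite{Bal} proved a bipartite version of the lower bound. The upper bound is deduced from a theorem of Alon and Kahale \cite{AlKa}, which states that every $n$-vertex graph $G$ with $\alpha(G)<k$ satisfies
\begin{equation}\label{eqn:oldtheta}
\vartheta(G)=O(n^{1-2/k}).
\end{equation}
For $k=3$ this goes back to Konyagin \cite{Kon}, and it is sharp by a construction of Alon \cite{Alon}. For large $k$, Feige \cite{Fei} constructed such graphs with $\vartheta(G)\geq n^{1-O(1/\log k)}$.

\subsection{Two examples}
To find many pairwise acute vectors, one would like to pick a vector, pass to the vectors that are acute to it, and repeat. The first example shows that some preparation is needed if each step is to cost only a factor $d^{o(1)}$.

\begin{example}\label{ex:sparse}
Fix $0<\gamma<1/2$ and let $w=\lfloor d^{1/2-\gamma}\rfloor$. Let $\bu$ be uniform on the vectors in $\R^d$ with $w$ coordinates equal to $\pm w^{-1/2}$ and the rest zero. Each such vector is orthogonal to all but an $O(d^{-2\gamma})$ proportion of the others. However, if we condition on the first coordinate being positive, which has probability at least $1/(2d)$, then almost all pairs become acute.
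\end{example}

We will show that one conditioning, at a cost polynomial in $d$, always makes a $d^{-\eps}$ proportion of the pairs acute. The tool is an upper bound on the fourth moment of $\ip{\bu}{\bu'}$ when $\bu$ is spread. The second example shows that such a bound has to lose a small power of $d$.

\begin{example}\label{ex:tensor}
Let $\bu=\bx_1\otimes\dots\otimes\bx_j$, where the factors are independent and uniform on the unit sphere of $\R^b$, so that $d=b^j$. As $b\to\infty$, the inner products of independent points of the sphere, multiplied by $\sqrt b$, converge in joint moments to independent standard Gaussians. Hence, given $L$, we can fix $b$ so that $\bu$ is $(L,\Gamma)$-spread for every $j$, with $\Gamma=1.1^j/d$. On the other hand, if $b$ is large then
\[
\E\ip{\bu}{\bu'}^4=\Big(\frac{3b}{b+2}\Big)^jd^{-2}\geq2^j\,\Gamma^2=d^{\log2/\log b}\,\Gamma^2 .
\]
\end{example}

\section{Main results}

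We begin with Erd\H{o}s' problem.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $k_0$ such that, for all $k\geq k_0$ and $d\geq2$,
\[
\cS_{k,2}(d)\leq\cA_k(d)\leq d^{\eps k}.
\]
\end{theorem}

Thus no exponent linear in $k$ can be correct in \eqref{eqn:oldS}. The same conclusion holds in $\mathbb{C}^d$ with the Hermitian inner product, whose real part is the inner product of $\R^{2d}$.

The second result does not involve the dimension. It shows that, for large $k$, the number $2$ in \eqref{eqn:oldtheta} can be replaced by any constant.

\begin{theorem}\label{thm:theta}
For every $C\geq1$ there are $c$ and $k_0$ such that the following holds for all $k\geq k_0$ and all $n$. If $\bv_1,\dots,\bv_n$ are unit vectors in a Euclidean space, no $k$ of which are pairwise acute, then
\[
\sum_{i=1}^n\ip{\bh}{\bv_i}^2\leq c\,n^{1-C/k}
\]
for every unit vector $\bh$. In particular, every $n$-vertex graph $G$ with $\alpha(G)<k$ satisfies $\vartheta(G)\leq c\,n^{1-C/k}$.
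\end{theorem}

For Lov\'asz' question, the Cauchy--Schwarz inequality gives $\|\bv_1+\dots+\bv_n\|^2\leq c\,n^{2-C/k}$. There is also a consequence for Ramsey graphs. Since $\vartheta(G)\vartheta(\overline G)\geq n$ \cite{Lov}, every $K_k$-free graph on $n$ vertices has $\vartheta(G)\geq n^{C/k}/c$. So although $R(k,m)=m^{k-1+o(1)}$ for fixed $k$ \cite{Bra}, bounding the independence number of a $K_k$-free graph by $\vartheta$ can only ever prove $R(k,m)\geq m^{o(k)}$.

Both theorems rest on the following inequality, which says that Example~\ref{ex:tensor} is qualitatively the worst case.

\begin{theorem}\label{thm:moment}
For every $0<\eps\leq1$ there are $L$ and $d_0$ with the following property. Let $d\geq d_0$ and $1/d\leq\Gamma\leq1$, and let $\bu$ be an $(L,\Gamma)$-spread random vector in the unit ball of $\R^d$. Then
\[
\E\ip{\bu}{\bu'}^4\leq d^{2\eps}\,\Gamma^2 .
\]
\end{theorem}

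Finally, for $\cA_k(d)$ the exponent in Theorem~\ref{thm:main} is correct up to a logarithmic factor.

\begin{theorem}\label{thm:lower}
For all sufficiently large $k$ and all $d\geq k^{10}$, we have $\cA_k(d)\geq d^{k/(500\log k)}$.
\end{theorem}

Our results do not determine the order of the exponent of $\cS_{k,2}(d)$. The $o(k)$ term that the proof gives is only very slightly sublinear (see Remark~\ref{rem:rate}). By Theorem~\ref{thm:lower}, an exponent $o(k/\log k)$ would require an argument that distinguishes right angles from obtuse ones. We also use positivity throughout, and so we obtain nothing over finite fields.

\subsection{Outline of the proofs of Theorems~\ref{thm:main}, \ref{thm:theta} and~\ref{thm:moment}}
To deduce the first two theorems from the third, we choose a weighted subset of the vectors that maximises its size times a large power of its mean squared inner product. This costs a factor $d^M$, where $M$ does not depend on $k$. A random vector from the subset is spread, so Theorem~\ref{thm:moment} shows that at least a $d^{-\eps}$ proportion of the pairs are acute. We pass to the vectors acute to a suitable element and repeat. The quantity being maximised loses only a factor $d^{O(\eps)}$ at each step, so the cost $d^M$ is paid just once.

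For Theorem~\ref{thm:moment}, let $Y_a=(\E\ip{\bu}{\bu'}^{2a})^{1/a}$. These numbers increase with $a$ and are at most $1$. We show that if $Y_a\geq d^{\eps}\Gamma$, then the sequence must later grow by a fixed power of $d$. This cannot happen indefinitely.

The number $Y_a^a$ is the sum of the squared eigenvalues of the operator $\rho_a=\E\,\bu^{\otimes a}(\bu^{\otimes a})^\top$. We place copies of a truncation of $\rho_a$ along the rows of an array of tensor factors, and examine the $a$ columns one at a time. In a column of length $N$, the correlation of our tensor with $\bu\otimes\dots\otimes\bu$ comes either from the large eigenvalues of $\rho_N$ or from the small ones. In the first case we project the column onto the corresponding eigenspaces. In the second we glue the tensor to a copy of itself along that column and apply the Cauchy--Schwarz inequality. If there are few gluings, the norm of the final tensor is controlled by $t(H,\bu)$ for a bipartite graph $H$, and is small. If there are many, each one has improved the correlation. Either way we obtain a high moment that is too large, unless much of the moment is already due to eigenvalues below a lower threshold. The threshold can only be lowered a bounded number of times.

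The gluing is a weighted form of the repeated Cauchy--Schwarz argument behind the uniformity norms of Gowers \cite{Gow} and the hypercube norms of Hatami \cite{Hat}. Comparing the rows and columns of an array is a feature of the work of Gowers, Green, Manners and Tao \cite{GGMT}. An additive result of a similar flavour, which also finds structure at polynomial cost from a small power saving, is the theorem of Cohen and Zakharov \cite{CoZa} on sets of moderate doubling in $\F_2^n$. The passage to a spread subset follows the ideas of \cite{KLM,KeLy}. We do not use any results from these papers.

\section{Preparations}

In this section and the next, $\bu$ is a random vector in the unit ball of $V=\R^d$. We call the factors of a tensor power of $V$ its \emph{slots}. Put
\[
T_m=\E\,\bu^{\otimes m}\in V^{\otimes m},\qquad
\rho_n=\E\,\bu^{\otimes n}(\bu^{\otimes n})^\top,\qquad
Y_n=\big(\E\ip{\bu}{\bu'}^{2n}\big)^{1/n}.
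\]
The tensor $T_m$ is symmetric, so $\ip{B}{T_m}$ does not depend on how the $m$ slots of a tensor $B$ are ordered. The operator $\rho_n$ is $T_{2n}$ viewed as a map on $V^{\otimes n}$. It is positive semidefinite and has trace at most $1$.

For $0<\ell\leq1$, let $Q_n(\ell)$ be the orthogonal projection onto the span of the eigenvectors of $\rho_n$ with eigenvalue greater than $\ell^n$. We measure the contribution of the other eigenvalues by
\[
F_n(\ell)=\big\|(I-Q_n(\ell))\rho_n\big\|^{2/n}=\Big(\sum_{\lambda\leq\ell^n}\lambda^2\Big)^{1/n},
\]
where $\lambda$ runs over the eigenvalues of $\rho_n$ with multiplicity.

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}[(i)]
\item $Y_1\leq Y_2\leq\dots\leq1$, and $\|T_m\|\leq Y_A^{m/4}$ whenever $1\leq m\leq2A$.
\item $F_n(\ell)\leq\ell$ and $F_n(1)=Y_n$.
\item $Q_n(\ell)\preceq\ell^{-n}\rho_n$.
\end{enumerate}
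\end{lemma}

\begin{proof}
We have $\|T_m\|^2=\E\ip{\bu}{\bu'}^m$, so (i) is the monotonicity of $L^p$ norms. For (ii), note that $\sum_{\lambda\leq\ell^n}\lambda^2\leq\ell^n\tr\rho_n\leq\ell^n$ and that $\|\rho_n\|^2=\|T_{2n}\|^2=Y_n^n$. Part (iii) is clear in an eigenbasis of $\rho_n$.
\end{proof}

We will use two standard facts about the order $\preceq$. If $0\preceq X\preceq X'$ and $0\preceq W\preceq W'$, then $X\otimes W\preceq X'\otimes W'$. If moreover the operators act on the same space, then $\tr(XW)\leq\tr(X'W')$.

The next lemma is the only place where the spread condition is used. Consider a tensor power of $V$ whose slots form an array $[N]\times[a]$, with $N$ rows and $a$ columns. We let $\rho_a^{\otimes N}$ act on it with one factor on each row.

\begin{lemma}\label{lem:array}
Let $J\subset[a]$, and let $\cK$ be a partition of $[N]\times([a]\setminus J)$ into blocks, each contained in a single column. Let $P=\bigotimes_{K\in\cK}Q_{|K|}(\ell)$, where the factor indexed by $K$ acts on the slots in $K$. If $\bu$ is $(L,\Gamma)$-spread and $N(a-|J|)\leq L$, then
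\[
\tr\big((I\otimes P)\,\rho_a^{\otimes N}\big)\leq(\Gamma/\ell)^{N(a-|J|)},
\]
where $I$ is the identity on the slots in $[N]\times J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}~(iii), $P\preceq\ell^{-N(a-|J|)}\bigotimes_K\rho_{|K|}$. Take independent copies $\bu_r$ and $\bu_K$ of $\bu$, one for each row $r$ and one for each block $K$. Then
\[
\tr\Big(\Big(I\otimes\bigotimes_K\rho_{|K|}\Big)\rho_a^{\otimes N}\Big)
=\E\prod_{r\in[N]}\|\bu_r\|^{2|J|}\prod_{K\in\cK}\ \prod_{(r,c)\in K}\ip{\bu_r}{\bu_K}^2 .
\]
A block meets a row in at most one slot. So the right side is at most $t(H,\bu)$, where $H$ is the bipartite graph in which a row is joined to the blocks that meet it. This graph has $N(a-|J|)$ edges, and the claim follows.
\end{proof}

We now describe what happens to a single column.

\begin{lemma}\label{lem:double}
Let $1\leq N<m$, and let $B\in V^{\otimes m}$ satisfy $\|B\|\leq1$. Select $N$ of its slots, and view $B$ as a linear map from $V^{\otimes(m-N)}$ to the space $V^{\otimes N}$ of the selected slots. Put $Q=Q_N(\ell)$. Then at least one of the following statements holds.
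\begin{enumerate}[(a)]
\item $|\ip{QB}{T_m}|\geq\frac12|\ip{B}{T_m}|$.
\item There is an operator $\Lambda$ on $V^{\otimes N}$ with $\|\Lambda\|\leq d^N$ such that the tensor $B'=B^\top\Lambda B\in V^{\otimes2(m-N)}$ satisfies $\|B'\|\leq1$ and
\[
\ip{B}{T_m}^2\leq6\,F_N(\ell)^{N/2}\,|\ip{B'}{T_{2(m-N)}}| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (a) fails. Then $\widetilde B=(I-Q)B$ satisfies $|\ip{\widetilde B}{T_m}|\geq\frac12|\ip{B}{T_m}|$. Define
\[
\Omega=\widetilde B\widetilde B^\top+d^{-N}I,\qquad\Lambda=(I-Q)\,\Omega^{-1/2}(I-Q).
\]
The space $V^{\otimes N}$ has dimension $d^N$, so $\tr\Omega\leq2$ and $\|\Lambda\|^2\leq\tr\Omega^{-1}\leq d^{2N}$. We have $B'=\widetilde B^\top\Omega^{-1/2}\widetilde B$. If $s_1,s_2,\dots$ are the singular values of $\widetilde B$, then
\[
\|B'\|^2=\sum_i\frac{s_i^4}{s_i^2+d^{-N}}\leq\sum_is_i^2\leq1 .
\]
Since $\widetilde B=(I-Q)\widetilde B$, we may write
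\[
\ip{\widetilde B}{T_m}=\E\,\big\langle\Omega^{-1/4}\widetilde B\,\bu^{\otimes(m-N)},\ \Omega^{1/4}(I-Q)\,\bu^{\otimes N}\big\rangle .
\]
The mean squared norm of the first vector is $\ip{B'}{T_{2(m-N)}}$. That of the second is
\[
\tr\big(\Omega^{1/2}(I-Q)\rho_N(I-Q)\big)\leq\|\Omega^{1/2}\|\,\|(I-Q)\rho_N\|\leq\sqrt2\,F_N(\ell)^{N/2}.
\]
The Cauchy--Schwarz inequality now gives (b), because $4\sqrt2<6$.
\end{proof}

We close the section with a standard consequence of a fourth moment bound.

\begin{lemma}\label{lem:positive}
Let $X$ be a real random variable with $\E X\geq0$, $\E X^2=\sigma^2>0$ and $\E X^4\leq\kappa\sigma^4$. Then $\Prob(X>0)\geq1/(4\kappa)$.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\E X^2\leq(\E|X|)^{2/3}(\E X^4)^{1/3}$, and so $\E|X|\geq\sigma/\sqrt\kappa$. Since $\E X\geq0$,
\[
\frac{\sigma}{2\sqrt\kappa}\leq\frac{\E|X|}2\leq\E\max\{X,0\}\leq\sigma\,\Prob(X>0)^{1/2}.\qedhere
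\]
\end{proof}

\section{Proof of Theorem~\ref{thm:moment}}

The main step transfers an upper bound on the functions $F_n$ from one threshold $\ell$ to another threshold $\ell'$. The price is that $n$ is restricted to a shorter range.

\begin{proposition}\label{prop:step}
Let $a\geq1$ and $A=a2^a$, and let $\bu$ be $(A,\Gamma)$-spread. Let $\ell,\ell'\in(0,1]$. Suppose that $F,Y>0$ satisfy
\[
Y_A\leq Y\qquad\text{and}\qquad F_n(\ell)\leq F\quad\text{for all }n\leq2^a .
\]
Write $Z=F_a(\ell')$. Then there is $\tau\in[0,1]$ such that both
\begin{align}
Z&\leq9\,F^{\tau/2}\,Y^{1-\tau/2},\label{eqn:step1}\\
Z^2&\leq9\,F^{\tau/2}\,Y^{1-\tau/2}\,d^{\tau}\,\ell'\,(\Gamma/\ell)^{1-\tau}.\label{eqn:step2}
\end{align}
\end{proposition}

\begin{proof}
We may assume that $Z>0$. Let
\[
B_0=Z^{-a/2}\,(I-Q_a(\ell'))\,\rho_a .
\]
This is a symmetric operator on $V^{\otimes a}$. Working in an eigenbasis of $\rho_a$, we see that
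\begin{equation}\label{eqn:B0}
\|B_0\|=1,\qquad\ip{B_0}{T_{2a}}=\tr(B_0\rho_a)=Z^{a/2},\qquad B_0^2\preceq(\ell'/Z)^a\rho_a .
\end{equation}

The operator $B_0^{\otimes N}$ has $Na$ input slots and $Na$ output slots. We arrange the output slots in an array $[N]\times[a]$, with one row for each copy of $B_0$. Given $J\subset[a]$ and a tensor $\beta$ on the slots $[N]\times J$, we write $\beta^\top\otimes I$ for the map that contracts these slots with $\beta$ and leaves the other columns alone.

We claim that for each $i=0,1,\dots,a$ there is a set $J\subset[i]$ and a tensor of the form
\begin{equation}\label{eqn:form}
B=P\,(\beta^\top\otimes I)\,B_0^{\otimes N}
\end{equation}
with the properties below. Here $j=|J|$ and $N=2^j$, and $m=N(2a-j)$ is the number of slots of $B$.
\begin{enumerate}[(I)]
\item The tensor $\beta$ lives on the slots $[N]\times J$, and $\|\beta\|^2\leq d^{jN}$.
\item The slots $[N]\times([i]\setminus J)$ are partitioned into blocks, each contained in a single column. The projection $P$ is the tensor product of $Q_{|K|}(\ell)$ on each block $K$ with the identity on the columns $i+1,\dots,a$.
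\item We have $\|B\|\leq1$ and $|\ip{B}{T_m}|\geq\big(3^{-i}Z^{a/2}F^{-j/4}\big)^N$.
\end{enumerate}

For $i=0$ we take $J=\emptyset$, $\beta=1$, $P=I$ and $B=B_0$, and use \eqref{eqn:B0}. Suppose that the claim holds for some $i<a$. Apply Lemma~\ref{lem:double} to $B$, selecting the $N$ slots in column $i+1$. Note that $P$ acts as the identity on these slots.

{\bf Case 1:} Statement (a) holds. We keep $J$ and $\beta$, declare column $i+1$ to be a new block, and replace $B$ by $Q_N(\ell)B$. Properties (I) and (II) hold. The norm does not increase, and the correlation with $T_m$ is multiplied by at least $1/2\geq3^{-N}$. So (III) holds as well.

{\bf Case 2:} Statement (b) holds. The tensor $B'=B^\top\Lambda B$ is obtained from $B\otimes B$ by contracting the two copies of column $i+1$ with $\Lambda$. Number the rows of the second copy from $N+1$ to $2N$. Up to the order of its slots,
\[
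B'=(P\otimes P)\,(\beta'^{\top}\otimes I)\,B_0^{\otimes2N},\qquad\text{where }\beta'=\beta\otimes\beta\otimes\Lambda .
\]
Here $\Lambda$ is regarded as a tensor on the $2N$ slots of column $i+1$. Thus $B'$ has the form \eqref{eqn:form} for the set $J\cup\{i+1\}$, and its blocks are the blocks of the two copies. This gives (II). Property (I) holds because
\[
\|\beta'\|^2\leq d^{2jN}d^{2N}=d^{(j+1)2N}.
\]
Finally, $\|B'\|\leq1$. Since $N\leq2^a$, we have $F_N(\ell)\leq F$, and so
\[
|\ip{B'}{T_{2(m-N)}}|\geq\tfrac16F^{-N/2}\big(3^{-i}Z^{a/2}F^{-j/4}\big)^{2N}\geq\big(3^{-(i+1)}Z^{a/2}F^{-(j+1)/4}\big)^{2N}.
\]
This gives (III) and completes the proof of the claim.

Now take $i=a$ and put $\tau=j/a$. Since $m\leq2A$, Lemma~\ref{lem:basic}~(i) shows that $|\ip{B}{T_m}|\leq\|B\|\,Y^{m/4}$. We compare this with (III) and raise both sides to the power $2/(aN)$, to obtain
\begin{equation}\label{eqn:compare}
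Z\leq9\,F^{\tau/2}\,Y^{1-\tau/2}\,\|B\|^{2/(aN)} .
\end{equation}
As $\|B\|\leq1$, this proves \eqref{eqn:step1}.

For a second bound on $\|B\|$ we use \eqref{eqn:form}. We have $\beta\beta^\top\preceq\|\beta\|^2I$ and $N(a-j)\leq A$. So (I), (II), \eqref{eqn:B0} and Lemma~\ref{lem:array} give
\begin{align*}
\|B\|^2&=\tr\big((\beta\beta^\top\otimes P)\,(B_0^2)^{\otimes N}\big)\\
&\leq d^{jN}\,(\ell'/Z)^{aN}\,\tr\big((I\otimes P)\,\rho_a^{\otimes N}\big)\\
&\leq d^{jN}\,(\ell'/Z)^{aN}\,(\Gamma/\ell)^{N(a-j)} .
\end{align*}
Hence $\|B\|^{2/(aN)}\leq d^\tau(\ell'/Z)(\Gamma/\ell)^{1-\tau}$. Substituting this into \eqref{eqn:compare} proves \eqref{eqn:step2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Define
\[
s=\lceil2/\eps\rceil,\qquad\delta_r=\eps(\eps/32)^r\quad(0\leq r\leq s),\qquad q=\lceil1/\delta_s\rceil .
\]
Let $a_0=2$ and $a_{i+1}=a_i2^{a_i}$. We take $L=a_{qs}$ and $d_0=9^{1/\delta_s}$. The theorem asserts that $Y_2\leq d^\eps\Gamma$, so suppose for a contradiction that $Y_2>d^\eps\Gamma$. We will show that
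\begin{equation}\label{eqn:growth}
Y_{a_{i+s}}\geq d^{\delta_s}\,Y_{a_i}\qquad\text{for }0\leq i\leq(q-1)s .
\end{equation}
Applying this $q$ times gives $Y_L\geq d\,Y_2>d\,\Gamma\geq1$, which contradicts Lemma~\ref{lem:basic}~(i).

Fix $i$ and put $Y=Y_{a_{i+s}}$, so that $\Gamma\leq d^{-\eps}Y$. Let $\ell_r=\min\{1,\Gamma d^{r\eps/2}\}$. Then $\ell_0=\Gamma$, and $\ell_s=1$ because $\Gamma\geq1/d$. We prove by induction on $r=0,1,\dots,s$ that
\begin{equation}\label{eqn:descent}
F_n(\ell_r)\leq d^{-\delta_r}\,Y\qquad\text{for all }n\leq a_{i+s-r}.
\end{equation}
By Lemma~\ref{lem:basic}~(ii), the case $r=s$, $n=a_i$ is \eqref{eqn:growth}. By the same lemma $F_n(\ell_0)\leq\Gamma\leq d^{-\eps}Y$, which is the case $r=0$.

Suppose that \eqref{eqn:descent} holds for some $r<s$, and let $a\leq a_{i+s-r-1}$. Then $2^a\leq a2^a\leq a_{i+s-r}\leq L$. So Proposition~\ref{prop:step} applies with this $Y$ and with
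\[
\ell=\ell_r,\qquad\ell'=\ell_{r+1},\qquad F=d^{-\delta_r}Y .
\]
Let $\tau$ be the number it provides, and let $Z=F_a(\ell_{r+1})$. If $\tau\geq\eps/8$, then \eqref{eqn:step1} gives
\[
Z\leq9\,d^{-\eps\delta_r/16}\,Y=9\,d^{-2\delta_{r+1}}\,Y .
\]
If $\tau<\eps/8$, we use \eqref{eqn:step2}. Since $F\leq Y$, $\ell/\Gamma\leq d$ and $\ell'/\ell\leq d^{\eps/2}$, it gives
\[
Z^2\leq9\,Y\,d^{2\tau}\,\Gamma\,\frac{\ell'}{\ell}\leq9\,Y^2\,d^{2\tau-\eps/2}\leq9\,Y^2\,d^{-\eps/4}.
\]
As $2\delta_{r+1}\leq\eps/8$, we again have $Z\leq9\,d^{-2\delta_{r+1}}Y$. Finally, $9\leq d^{\delta_s}\leq d^{\delta_{r+1}}$, so in both cases $Z\leq d^{-\delta_{r+1}}Y$. This completes the induction and the proof.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:theta}}

We deduce both theorems from one statement, in which the vectors may be repeated and the dimension is arbitrary.

\begin{proposition}\label{prop:clique}
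For every $0<\eps\leq1$ there are $M$ and $D_0\geq2$ such that the following holds for all $D\geq D_0$ and $k\geq1$. Let $\bv_1,\dots,\bv_n$ be unit vectors in a Euclidean space such that
\begin{equation}\label{eqn:hyp}
\Big\|\sum_{i=1}^n\mu_i\,\bv_i\bv_i^\top\Big\|\geq\frac1D\qquad\text{for every probability vector }(\mu_1,\dots,\mu_n).
\end{equation}
If $n\geq D^{M+\eps k}$, then there are $k$ distinct indices whose vectors are pairwise acute.
\end{proposition}

Put $\xi=\eps/16$, and let $L$ and $d_0$ be given by Theorem~\ref{thm:moment} with $\xi$ in place of $\eps$. We set
\[
\eta=\xi/L,\qquad M=1/\eta,\qquad D_0=\max\{d_0,64^{1/\xi}\}.
\]

A \emph{weight} is a vector $w\in[0,1]^n$, and its size is $|w|=\sum_iw_i$. For $w\neq0$ define
\[
\rho(w)=\frac1{|w|}\sum_{i=1}^nw_i\,\bv_i\bv_i^\top,\qquad\sigma(w)=\|\rho(w)\|,\qquad\Psi(w)=|w|\,\sigma(w)^{1/\eta}.
\]
Then $1/D\leq\sigma(w)\leq1$. In particular $\Psi(w)\leq|w|$, so $\Psi$ is continuous if we put $\Psi(0)=0$. We call a non-zero weight $w$ \emph{extremal} if $\Psi(w')\leq\Psi(w)$ for every weight $w'\leq w$, where the comparison is coordinatewise. By compactness, for every non-zero weight $w^*$ there is an extremal weight $w\leq w^*$ with $\Psi(w)\geq\Psi(w^*)$.

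\begin{lemma}\label{lem:extremal}
Let $w$ be extremal and $\sigma=\sigma(w)$. Let $\iota$ be a random index that equals $i$ with probability $w_i/|w|$, and let $\bu=\bv_\iota$.
\begin{enumerate}[(i)]
\item For every $f:[n]\to[0,1]$, we have $\|\E f(\iota)\,\bu\bu^\top\|\leq\sigma\,(\E f(\iota))^{1-\eta}$.
\item Every non-zero weight $w'\leq w$ satisfies $\sigma(w')\geq(1-\eta)\sigma$.
\item $\Prob(\ip{\bu}{\bu'}>0)\geq D^{-15\xi}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is a rearrangement of $\Psi(fw)\leq\Psi(w)$.

For (ii), let $w_i>0$. Decreasing $w_i$ cannot increase $\Psi$, so
\[
0\leq\frac{\partial\log\Psi}{\partial w_i}=\frac1{\eta|w|}\Big(\frac{\ip{\rho(w)}{\bv_i\bv_i^\top}}{\sigma^2}-(1-\eta)\Big).
\]
Averaging over $i$ with the weight $w'$ gives $(1-\eta)\sigma^2\leq\ip{\rho(w)}{\rho(w')}\leq\sigma\,\sigma(w')$.

For (iii) we first reduce the dimension. Let $d=\lceil D^4\rceil$, so that $d_0\leq d\leq D^5$. By enlarging the ambient space we may assume that its dimension exceeds $d$. Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of $\rho(w)$, whose sum is $1$. Let $\Pi$ be the orthogonal projection onto the span of the first $d$ eigenvectors, and put $\bm z=\Pi\bu$. Since $\|\Pi W\Pi\|\leq\|W\|$ for every operator $W$, the bound in (i) also holds with $\bm z$ in place of $\bu$.

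We check that $\bm z$ is spread. Let $xy$ be an edge of a graph $H$, and condition on the random indices at all vertices other than $x$ and $y$. The product over the edges of $H-xy$ then has the form $R\,f(\iota_x)\,g(\iota_y)$, where $R$, $f$ and $g$ take values in $[0,1]$ and depend on the conditioning. By (i),
\[
\E\,f(\iota_x)g(\iota_y)\ip{\bm z_x}{\bm z_y}^2=\big\langle\E f(\iota)\bm z\bm z^\top,\ \E g(\iota)\bm z\bm z^\top\big\rangle\leq\sigma^2\big(\E f(\iota)\,\E g(\iota)\big)^{1-\eta}.
\]
We multiply by $R\leq R^{1-\eta}$, remove the conditioning and apply Jensen's inequality. This gives
\[
t(H,\bm z)\leq\sigma^2\,t(H-xy,\bm z)^{1-\eta}.
\]
For $h\leq L$ we have $(1-\eta)^h\geq1-\eta L=1-\xi$. So removing the edges one by one shows that $t(H,\bm z)\leq\sigma^{2(1-\xi)e(H)}$ whenever $e(H)\leq L$. Thus $\bm z$ is $(L,\Gamma)$-spread with $\Gamma=\sigma^{2(1-\xi)}$. Note that $1/d\leq\Gamma\leq1$ and $\Gamma\leq D^{2\xi}\sigma^2$. Theorem~\ref{thm:moment} gives
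\[
\E\ip{\bm z}{\bm z'}^4\leq d^{2\xi}\,\Gamma^2\leq D^{14\xi}\sigma^4 .
\]

Now let $X=\ip{\bu}{\bu'}$ and $X_0=X-\ip{\bm z}{\bm z'}=\ip{(I-\Pi)\bu}{(I-\Pi)\bu'}$. Since $|X_0|\leq1$,
\[
\E X_0^4\leq\E X_0^2=\sum_{i>d}\lambda_i^2\leq\lambda_{d+1}\leq\frac1d\leq\sigma^4 .
\]
By Minkowski's inequality, $\E X^4\leq16D^{14\xi}\sigma^4$. We also have $\E X^2=\sigma^2$ and $\E X=\|\E\bu\|^2\geq0$. Lemma~\ref{lem:positive} gives $\Prob(X>0)\geq D^{-14\xi}/64\geq D^{-15\xi}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clique}]
Write $p=D^{-15\xi}$. Suppose that $w$ is an extremal weight with $\Psi(w)\geq D^\eps$. Then $|w|\geq D^{16\xi}\geq2/p$. By Lemma~\ref{lem:extremal}~(iii) there is an index $i$ with $w_i>0$ and $\Prob(\ip{\bv_i}{\bu}>0)\geq p$. Let $w^*$ be the restriction of $w$ to the set
\[
\{i'\neq i:\ip{\bv_i}{\bv_{i'}}>0\}.
\]
Then $|w^*|\geq p|w|-1\geq p|w|/2$. Since $(1-\eta)^{1/\eta}\geq1/4$, Lemma~\ref{lem:extremal}~(ii) gives
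\[
\Psi(w^*)\geq\frac p8\,\Psi(w)\geq D^{-\eps}\,\Psi(w).
\]
We record the index $i$ and replace $w$ by an extremal weight below $w^*$, on which $\Psi$ is at least $\Psi(w^*)$.

The all-ones weight has $\Psi\geq nD^{-M}\geq D^{\eps k}$. Starting from an extremal weight with $\Psi\geq D^{\eps k}$, we can therefore carry out this step $k$ times. The supports of the weights are nested, so the $k$ recorded indices are distinct and their vectors are pairwise acute.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eps\leq1$. Let $M$ and $D_0$ be as in Proposition~\ref{prop:clique}. Take $\cA_k(d)$ non-zero vectors in $\R^d$, no $k$ of which are pairwise acute, and scale them to unit length. A symmetric operator on $\R^d$ with trace $1$ has norm at least $d^{-1/2}$, so \eqref{eqn:hyp} holds with $D=\sqrt d$. If $d\geq D_0^2$ and $k\geq M/\eps$, we conclude that
\[
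\cA_k(d)<d^{(M+\eps k)/2}\leq d^{\eps k}.
\]
If $2\leq d<D_0^2$, cover the unit sphere by at most $5^{D_0^2}$ sets of diameter at most $1$. Vectors in the same set are pairwise acute. Hence $\cA_k(d)\leq5^{D_0^2}(k-1)\leq2^{\eps k}\leq d^{\eps k}$ once $k$ is large in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
Apply Proposition~\ref{prop:clique} with $\eps=1/(2C)$, and let $k\geq(M+1)/\eps$. Put $\Theta=\sum_i\ip{\bh}{\bv_i}^2$. We may assume that $\Theta>0$. Let $D=D_0n/\Theta$. Then $D\geq D_0$, because $\Theta\leq n$. Consider the set
\[
U=\{i\in[n]:\ip{\bh}{\bv_i}^2\geq1/D\}.
\]
The indices outside $U$ contribute at most $n/D\leq\Theta/2$ to $\Theta$, so $|U|\geq\Theta/2\geq n/D$. The vectors indexed by $U$ satisfy \eqref{eqn:hyp}, since $\|W\|\geq\ip{\bh}{W\bh}$ for every operator $W$. Therefore $n/D<D^{M+\eps k}$, and so
\[
n<D^{M+1+\eps k}\leq D^{2\eps k}=D^{k/C}.
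\]
This rearranges to $\Theta\leq D_0\,n^{1-C/k}$, which is the first assertion with $c=D_0$. The second follows from \eqref{eqn:theta}, because pairwise acute vectors there correspond to an independent set of $G$.
\end{proof}

\begin{remark}\label{rem:rate}
For small $\eps$, the number $L=a_{qs}$ in the proof of Theorem~\ref{thm:moment} is at most a tower of twos of height $\exp(O(\eps^{-1}\log(1/\eps)))$. The same is then true of $k_0$ in Theorem~\ref{thm:main}. So the exponent that we obtain is $O\big(k/\sqrt{\log\log^*k}\big)$, where $\log^*$ is the iterated logarithm. It would be very interesting to prove Theorem~\ref{thm:moment} with $L=\exp(O(1/\eps))$. By the argument of this section and Theorem~\ref{thm:lower}, that would show that the exponent of $\cA_k(d)$ has order exactly $k/\log k$.
\end{remark}

\section{Proof of Theorem~\ref{thm:lower}}

We use the random tensor product method of \cite{BeSc,Fei,AlSz}, applied to points of a sphere. Related spherical constructions appear in \cite{FLS}. Throughout this section $k$ is sufficiently large and $b=k^5$.

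\begin{lemma}\label{lem:sphere}
Let $\bx_1,\dots,\bx_k$ be independent and uniform on the unit sphere of $\R^b$, and let $\Phi=\prod_{i<i'}\sqrt b\,|\ip{\bx_i}{\bx_{i'}}|$. Then $\E\,\Phi\leq e^{-k^2/20}$.
\end{lemma}

\begin{proof}
Let $E_m$ be the event that $|\ip{\bx_i}{\bx_{i'}}|\leq1/(100k)$ for all $i<i'\leq m$. Fix $\bx_1,\dots,\bx_m$ satisfying $E_m$, where $2\leq m<k$. The eigenvalues of their Gram matrix $G$ lie in $[0.99,1.01]$. Let $\bm g$ be a standard Gaussian vector in $\R^b$. Its direction is uniform and independent of its length, and $\E\|\bm g\|^m\geq b^{m/2}$. Hence
\[
\E_{\bx_{m+1}}\prod_{i\leq m}\sqrt b\,|\ip{\bx_i}{\bx_{m+1}}|\leq\E_{\bm g}\prod_{i\leq m}|\ip{\bx_i}{\bm g}| .
\]
The vector $(\ip{\bx_i}{\bm g})_{i\leq m}$ is a centred Gaussian with covariance $G$. Its density is at most $(1.01/0.99)^{m/2}$ times the density of the centred Gaussian with covariance $1.01I$. So the right side is at most
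\[
\Big(\frac{1.01}{0.99}\cdot1.01\cdot\frac2\pi\Big)^{m/2}\leq0.82^m .
\]
For $m=1$ the corresponding expectation is at most $1$, by the Cauchy--Schwarz inequality. Integrating out $\bx_k,\bx_{k-1},\dots,\bx_2$ in turn gives $\E\,\Phi\bm1_{E_k}\leq0.82^{\binom k2-1}$.

By the standard bound $\Prob(|\ip{\bx_1}{\bx_2}|>y)\leq2e^{-by^2/2}$, the event $E_k$ fails with probability at most $k^2e^{-k^3/20000}$. We always have $\Phi\leq b^{k^2/4}$. The lemma follows, since $\log0.82<-0.19$ and $k$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $j=\lfloor\log d/(10\log k)\rfloor\geq1$, so that $b^{2j}\leq d$. For a tuple $\bx=(\bx^1,\dots,\bx^j)$ of unit vectors in $\R^b$, define
\[
\bv(\bx)=\bigotimes_{r=1}^j\sqrt b\,\bx^r(\bx^r)^\top-\big(I/\sqrt b\,\big)^{\otimes j}\in\big(\R^{b\times b}\big)^{\otimes j}.
\]
Expanding the inner product gives
\[
\ip{\bv(\bx)}{\bv(\by)}=W(\bx,\by)-1,\qquad\text{where}\quad W(\bx,\by)=\prod_{r=1}^jb\,\ip{\bx^r}{\by^r}^2 .
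\]
In particular, $\bv(\bx)\neq\bm0$.

Choose $n=\lfloor e^{jk/20}\rfloor$ tuples, with all their entries independent and uniform on the sphere. Almost surely they give $n$ distinct vectors. If $k$ given vectors are pairwise acute, then the product of $W^{1/2}$ over their $\binom k2$ pairs exceeds $1$. By Markov's inequality and Lemma~\ref{lem:sphere}, this has probability at most $(\E\,\Phi)^j\leq e^{-jk^2/20}$. The expected number of pairwise acute $k$-sets is thus at most $\binom nke^{-jk^2/20}<1$, so for some choice there are none. Since $j\geq\log d/(20\log k)$ and $d\geq k^{10}$,
\[
\cA_k(d)\geq n\geq\tfrac12\,d^{k/(400\log k)}\geq d^{k/(500\log k)}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N. Alon, \emph{Explicit Ramsey graphs and orthonormal labelings}, Electron. J. Combin. \textbf{1} (1994), R12.

\bibitem{AlKa} N. Alon and N. Kahale, \emph{Approximating the independence number via the $\vartheta$-function}, Math. Programming \textbf{80} (1998), 253--264.

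\bibitem{AlSz} N. Alon and M. Szegedy, \emph{Large sets of nearly orthogonal vectors}, Graphs Combin. \textbf{15} (1999), 1--4.

\bibitem{Bal} I. Balla, \emph{Orthonormal representations, vector chromatic number, and extension complexity}, arXiv:2310.17482.

\bibitem{BLS} I. Balla, S. Letzter and B. Sudakov, \emph{Orthonormal representations of $H$-free graphs}, Discrete Comput. Geom. \textbf{64} (2020), 654--670.

\bibitem{BeSc} P. Berman and G. Schnitger, \emph{On the complexity of approximating the independent set problem}, Inform. and Comput. \textbf{96} (1992), 77--94.

\bibitem{Bra} D. Brada\v{c}, \emph{Off-diagonal Ramsey numbers}, arXiv:2605.28793.

\bibitem{ChHa} D. Chawin and I. Haviv, \emph{Nearly orthogonal sets over finite fields}, arXiv:2402.08274.

\bibitem{CoZa} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\F_2^n$ intersect subspaces}, arXiv:2512.19884.

\bibitem{Dea} L. Deaett, \emph{The minimum semidefinite rank of a triangle-free graph}, Linear Algebra Appl. \textbf{434} (2011), 1945--1955.

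\bibitem{Fei} U. Feige, \emph{Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function}, Combinatorica \textbf{17} (1997), 79--90.

\bibitem{FLS} U. Feige, M. Langberg and G. Schechtman, \emph{Graphs with tiny vector chromatic numbers and huge chromatic numbers}, SIAM J. Comput. \textbf{33} (2004), 1338--1368.

\bibitem{FuSt} Z. F\"uredi and R. Stanley, \emph{Sets of vectors with many orthogonal pairs}, Graphs Combin. \textbf{8} (1992), 391--394.

\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. \textbf{11} (2001), 465--588.

\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{Marton's conjecture in abelian groups with bounded torsion}, arXiv:2404.02244.

\bibitem{Hat} H. Hatami, \emph{Graph norms and Sidorenko's conjecture}, Israel J. Math. \textbf{175} (2010), 125--150.

\bibitem{HMMW} I. Haviv, S. Mattheus, A. Milojevi\'c and Y. Wigderson, \emph{Larger nearly orthogonal sets over finite fields}, arXiv:2404.01057.

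\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, Proc. 56th ACM Symposium on Theory of Computing, 2024.

\bibitem{KeLy} Z. Kelley and X. Lyu, \emph{More efficient sifting for grid norms, and applications to multiparty communication complexity}, arXiv:2505.01587.

\bibitem{Kon} S. V. Konyagin, \emph{Systems of vectors in Euclidean space and an extremal problem for polynomials}, Mat. Zametki \textbf{29} (1981), 63--74.

\bibitem{Lov} L. Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory \textbf{25} (1979), 1--7.

\bibitem{MoPe} A. Mohammadi and G. Petridis, \emph{Almost orthogonal subsets of vector spaces over finite fields}, arXiv:2101.09597.

\bibitem{NeRo} J. Ne\v{s}et\v{r}il and M. Rosenfeld, \emph{Embedding graphs in Euclidean spaces, an exploration guided by Paul Erd\H{o}s}, Geombinatorics \textbf{6} (1997), 143--155.

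\bibitem{Rose} M. Rosenfeld, \emph{Almost orthogonal lines in $E^d$}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. \textbf{4} (1991), 489--492.

\end{thebibliography}

\end{document}
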